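\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sd}{\mathbin{\triangle}}
\newenvironment{pf}{\noindent{\em Proof}: }{\hfill\rule{1.2ex}{1.2ex}\par\bigskip}

\begin{document}
\title{An M-embedded space without the weak fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a $c_0$-sum of separable reflexive spaces in which a weakly
compact convex set admits a contractive self-map without fixed points.
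Thus the weak fixed point property can fail in a Banach space which
contains no copy of $l^1$, and even in an M-embedded space with separable
dual. It can also fail in a Banach lattice with separable dual.
\end{abstract}
\maketitle

Extending a theorem of Dowling and Lennard \cite{DL}, Pfitzner \cite{Pf}
proved that nonreflexive subspaces of L-embedded and of M-embedded spaces
fail the fixed point property. (Definitions are recalled below.) The maps
responsible for this come from asymptotically isometric copies of $l^1$
and $c_0$, and their domains are not weakly compact. For weakly compact
domains the two classes have so far looked very different. The L-embedded
space $L^1[0,1]$ fails the weak fixed point property by Alspach's example
\cite{Al}, even for contractive maps \cite{BLS}. On the other hand, the
basic M-embedded spaces $c_0$ and $K(l^2)$ have this property
\cite{Ma,DR}, and so do all spaces with property (M) \cite{GS}.

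The positive theory has recently advanced a great deal. Every reflexive
space has the fixed point property \cite{OAI}, and the argument extends to
weakly compact convex sets in spaces with the Radon-Nikod\'ym property
(\cite{Ta}, as quoted in \cite[Sec.\ 6]{Ba}). Barroso \cite{Ba} proved the
weak fixed point property for every equivalent norm on $c_0$, on
$c_0$-sums of Schur spaces, and on $c_0(l^p)$ for
$(3+\sqrt5)/2<p<\infty$. To our knowledge, every space for which a
counterexample has been published contains $L^1[0,1]$. It is therefore
natural to ask whether failure of the weak fixed point property forces at
least a copy of $l^1$, or a nonseparable dual.

We show that it does not. A $c_0$-sum of separable reflexive spaces can
fail the weak fixed point property (Theorem \ref{main}). Such a space is
M-embedded and has separable dual. In particular the theorems on
reflexive spaces and on $c_0$ have no common extension to $c_0(E)$ with
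$E$ reflexive. A variant of the construction gives a Banach lattice with
separable dual (Proposition \ref{lattice}).

The construction may be pictured as follows. A particle runs down the
integers and collects labels. It receives the label $n$ unless one of the
larger labels which it already carries is detected by a certain random
test. There are few enough tests to make each single level weakly compact
(Lemma \ref{thin}), and enough of them to ensure that the tests of level
$n$ detect almost nothing when $n$ is large (Lemma \ref{null}). At a fixed
point the label $n$ would then have to be both rare and frequent.

Several devices are borrowed. The tests are a probabilistic version of the
norming sets built from averages of growing lengths by Odell and
Schlumprecht \cite{OS} and by Argyros and Motakis \cite{AM}. The use of
compact sets of measures on a countable space is related to Preiss'
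theorem that on the rationals such sets need not be uniformly tight
\cite{Pr}. We use a sup-inf operator as in stochastic games \cite{Sh}, the
interpolation method of \cite{DFJP}, and series of nonexpansive maps as in
\cite{Br}.\medskip

A map $T$ on a subset of a Banach space is {\em nonexpansive} if
$\norm{Tx-Ty}\le\norm{x-y}$ for all $x,y$, and {\em contractive} if the
inequality is strict for $x\neq y$. A space has the {\em (weak) fixed
point property} if every nonexpansive self-map of a nonempty closed
bounded (weakly compact) convex subset has a fixed point. A space $X$ is
{\em L-embedded} if $X''=X\oplus_1X_s$ for some subspace $X_s$, and {\em
M-embedded} if $X'''=X'\oplus_1X^\perp$. We refer to \cite{HWW} for these
notions. Scalars are real.

Apart from textbook facts we need only the following result
\cite[Lem.\ 1]{DFJP}. {\em Let $W$ be a weakly compact convex symmetric
subset of a Banach space $Z$, and let $\norm{\cdot}_j$ be the gauge of
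$2^jW+2^{-j}B_Z$. The vectors $v\in Z$ for which
$(\sum_{j\ge1}\norm v_j^2)^{1/2}$ is finite form, with this norm, a
reflexive Banach space. Its unit ball contains $W$ and its inclusion into
$Z$ is continuous.}\medskip

We fix some notation. For $n\in\N=\{1,2,\ldots\}$ put
$\N_n=\{n,n+1,\ldots\}$ and
\[
\eps_n=2^{-n},\qquad L_n=2^{n+3},\qquad N_1=1,\qquad N_{n+1}=N_n+2^{L_n}.
\]
Intervals $[k,m)$ are intervals of integers. Let $\Omega$ be the Cantor
space of all subsets of $\N$. For finite $B\subset\N$ consider the clopen
sets
\[
H(B)=\{C\in\Omega: C\cap B\ne\emptyset\},\qquad H_n=H(\{n\}).
\]
Unless stated otherwise, a {\em measure} is a Borel probability on
$\Omega$. The measures form a compact metrizable space under convergence
on clopen sets.

A {\em random set} is a random variable which takes finitely many values,
all of them finite subsets of $\N$. It is {\em of class} $\mathcal Q$ if
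its law belongs to $\mathcal Q$. We enlarge the underlying probability
space whenever convenient. The {\em range} of such a law is the union of
the sets to which it gives positive mass. Laws $\pi_1,\pi_2,\ldots$ are
{\em successive} if for $i<j$ each element of the range of $\pi_i$ is
smaller than each element of the range of $\pi_j$. Empty ranges are
allowed.

Let $\cA_i$ and $\cP_n$ ($i,n\in\N$) be the smallest families of laws of
random sets which satisfy the following two rules, where
$\cP=\bigcup_n\cP_n$.
\begin{itemize}
\item[(a)] $\cA_i$ is convex, contains $\delta_\emptyset$, and contains
$4^{-i}(\pi_1+\dots+\pi_{4^i})$ for all successive
$\pi_1,\dots,\pi_{4^i}\in\cP$.
\item[(b)] A random set $A\subset\N_n$ is of class $\cP_n$ whenever
\[
A\subset\{n\}\cup A_1\cup\dots\cup A_{N_n}
\]
for some random sets $A_i$ of class $\cA_i$. No independence is required.
\end{itemize}
By minimality, $\cA_i$ is the convex hull of the averages in (a), and
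$\cP_n$ consists exactly of the laws described in (b). It follows that
$\cA_{i+1}\subset\cA_i$, that $\cP_n$ is convex, and that
$\delta_{\{n\}}\in\cP_n$. If $A$ is of class $\cP_n$ then so is every
random subset of $A$, and $A\cap\N_m$ is of class $\cP_m$ for $m\ge n$.

Moreover every finite $B\subset\N_n$ has positive mass for some law in
$\cP_n$. To see this, note that
$\frac14\pi+\frac34\delta_\emptyset\in\cA_1$ for $\pi\in\cP$. If
$k=\min B$ and $B\setminus\{k\}$ has positive mass for a law in $\cP$,
then one application of (b) gives the same for $B$ and $\cP_k$, and a
second one for $B$ and $\cP_n$. Induction on the size of $B$ proves the
claim.

Although the definition is recursive, it produces no infinite sets in the
limit.

\begin{lemma}\label{thin}
Every measure in the closure of $\cP$ is carried by the finite sets.
\end{lemma}
\begin{pf}
Let $I\subset\Omega$ be the Borel set of all infinite sets. For a family
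$\mathcal Q$ of measures put
$d(\mathcal Q)=\sup\{\nu(I):\nu\in\overline{\mathcal Q}\}$, and let
$d=d(\cP)$.

Let $\cB_i$ be the set of averages in (a). Passing to subsequences, we
write a given $\nu\in\overline{\cB_i}$ as $4^{-i}\sum_j\nu_j$, where
$\nu_j=\lim_k\pi_j^k$ and $\pi_1^k,\dots,\pi_{4^i}^k\in\cP$ are successive
for each $k$. If $\nu_j(I)>0$ then the maximum of the range of $\pi_j^k$
tends to infinity with $k$, hence $\nu_{j'}=\delta_\emptyset$ for all
$j'>j$. So at most one $\nu_j$ charges $I$, and $d(\cB_i)\le4^{-i}d$. Each
element of $\overline{\cA_i}$ is the barycentre of a probability on the
compact set $\overline{\cB_i}$, and the barycentric formula extends from
clopen sets to Borel sets. Therefore $d(\cA_i)\le4^{-i}d$.

Now let $\nu\in\overline{\cP_n}$. Approximate $\nu$ by laws of sets $A$ as
in (b) and take an accumulation point of the joint laws of
$(A,A_1,\dots,A_{N_n})$. The inclusion in (b) defines a closed subset of
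$\Omega^{N_n+1}$, so it holds almost surely in the limit. Hence
\[
\nu(I)\le\sum_{i\le N_n}d(\cA_i)\le d/3.
\]
Finally, if $\pi_k\in\cP_{n_k}$ and $n_k\to\infty$ then
$\pi_k\to\delta_\emptyset$. Thus $d\le d/3$, that is $d=0$.
\end{pf}

Let $M$ be the set of measures $\mu$ such that
\begin{equation}\label{defM}
\E\,\mu(H_m\cap H(A))\le\eps_m
\end{equation}
for all $m\in\N$ and all random sets $A\subset\N_{m+1}$ of class
$\cA_{N_{m+1}}$. The set $M$ is convex and compact and contains
$\delta_\emptyset$. Put
\[
\rho_n(\mu)=\sup\{\E\,\mu(H(A)): A\mbox{ of class }\cP_n\}.
\]

\begin{lemma}\label{null}
For every $\mu\in M$ we have $\rho_n(\mu)\to0$.
\end{lemma}
\begin{pf}
Otherwise there are $\delta>0$, $n_1<n_2<\dots$ and successive laws
$\pi_k\in\cP_{n_k}$ such that the functions
$f_k(C)=\pi_k\{A:A\cap C\neq\emptyset\}$ satisfy $\int f_k\,d\mu>\delta$.
We may assume that $f_k\to f$ weakly in $L^2(\mu)$. Then $f\ge0$ and
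$\int f\,d\mu\ge\delta$.

Fix $m$ and put $r=4^{N_{m+1}}$. For large $k$, condition (\ref{defM})
applies to the law $(\pi_{k+1}+\dots+\pi_{k+r})/r$ and gives
\[
\int_{H_m}\frac{f_{k+1}+\dots+f_{k+r}}r\,d\mu\le\eps_m.
\]
Hence $\int_{H_m}f\,d\mu\le\eps_m$ for every $m$. Since
$f_k\le\sum_{m\ge n_k}1_{H_m}$, we obtain
$\int f_kf\,d\mu\le2\eps_{n_k}$. Letting $k\to\infty$ yields
$\int f^2\,d\mu=0$, a contradiction.
\end{pf}

Next we define the reflexive summands. For a clopen set $U\subset\Omega$
let $s(U)$ be the smallest finite set of coordinates on which membership
in $U$ depends. Let $\cG_n$ be the countable algebra of clopen sets $U$
with $s(U)\subset\N_n$, and put
\[
U|k=\{C\in\Omega:C\cap[1,k)\in U\}.
\]
Then $s(U|k)\subset s(U)\cap[1,k)$ and $(U|k)|j=U|\min(j,k)$, and $U|k=U$
for large $k$.

A random element $G$ of $\cG_n$ with finitely many values is called
{\em $n$-admissible} if $s(G)$ is of class $\cP_n$. The laws of these
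elements form a convex set. Let $X_n$ be the space of functions
$v:\cG_n\to\R$ with
\[
\norm v_{X_n}=\sup\{\E|v(G)|:G\mbox{ is $n$-admissible}\}<\infty.
\]
Each $U\in\cG_n$ is attained with positive probability by some
$n$-admissible $G$. Hence the evaluations are continuous and $X_n$ is a
Banach space. Also $\norm v_{X_n}\le\norm v_\infty$.

We call $(U,k,m)$ an {\em $n$-gap} if $U\in\cG_n$, $n\le k\le m$ and
$s(U)\cap[k,m)=\emptyset$. In this case
\begin{equation}\label{gap}
(U|j)\sd(U|k)\subset H(s(U)\cap\N_m)\qquad\mbox{for all }j\ge k.
\end{equation}
Put
\[
\gamma_\mu(U,m)=\mu\bigl(H(s(U)\cap\N_m)\bigr)+\eps_m.
\]
Let $W_n$ be the set of all $v:\cG_n\to[-1,1]$ for which there is
$\mu\in M$ with
\begin{equation}\label{defW}
|v(U)-v(U|k)|\le2^{k+5}\gamma_\mu(U,m)
\qquad\mbox{for all $n$-gaps }(U,k,m).
\end{equation}

\begin{lemma}\label{compact}
The set $W_n$ is convex, symmetric and weakly compact in $X_n$. Its weak
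topology is the topology of pointwise convergence.
\end{lemma}
\begin{pf}
The right hand side of (\ref{defW}) is affine and continuous in $\mu$.
Hence $W_n$ is convex and symmetric, and it is compact and metrizable for
pointwise convergence. It remains to show that a pointwise null sequence
$(w_i)$ in $W_n$ is weakly null.

If it is not, then after passing to a subsequence there is $\delta>0$ such
that all convex combinations of the $w_i$ have norm greater than $\delta$.
The same then holds for the $|w_i|$. For each $j$ the vectors
$(\E|w_i(G)|)_{i\le j}$, with $G$ $n$-admissible, form a convex subset of
$\R^j$. By the separation theorem it meets $(\delta,\infty)^j$. Thus there
are $n$-admissible $G_j$ with
\begin{equation}\label{large}
\E|w_i(G_j)|>\delta\qquad\mbox{for all }i\le j.
\end{equation}
We may assume that the laws of $s(G_j)$ converge to a measure $\nu$.

By Lemma \ref{thin} there is $k\ge n$ with
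$\nu\{C:C\cap\N_k\neq\emptyset\}<\delta/4$. Only finitely many
$U\in\cG_n$ satisfy $s(U)\subset[1,k)$. Choose $i$ such that
$|w_i(U)|<\delta/4$ for all of them, and let $\mu\in M$ satisfy
(\ref{defW}) for $w_i$. By Lemma \ref{null} there is $m\ge k$ with
$2^{k+5}(\rho_m(\mu)+\eps_m)<\delta/4$. Since $H([k,m))$ is clopen, there
is $j\ge i$ such that $s(G_j)$ meets $[k,m)$ with probability less than
$\delta/4$. Outside this event $(G_j,k,m)$ is an $n$-gap. As
$s(G_j)\cap\N_m$ is of class $\cP_m$, we get
\[
\E|w_i(G_j)|\le\frac\delta4+\E|w_i(G_j|k)|+2^{k+5}\,\E\gamma_\mu(G_j,m)
\le\frac{3\delta}4,
\]
contrary to (\ref{large}).
\end{pf}

Let $\norm\cdot_{n,j}$ be the gauge of $2^jW_n+2^{-j}B_{X_n}$, and let
$E_n$ be the reflexive space given by \cite{DFJP}, with norm
$\norm v_{E_n}=(\sum_j\norm v_{n,j}^2)^{1/2}$. The evaluations are
continuous on $E_n$ and separate its points. So on the weakly compact unit
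ball of $E_n$, which contains $W_n$, the weak topology is the metrizable
topology of pointwise convergence. In particular $E_n$ is separable.
Observe also that
\begin{equation}\label{small}
\norm v_{E_n}^2\le\sum_{j\ge1}\min\bigl(2^{-j},2^j\norm v_{X_n}\bigr)^2
\qquad\mbox{for }v\in W_n.
\end{equation}

Our convex set will be made of functions which behave approximately like
measures. We say that $\mu\in M$ {\em controls} a function
$x:\cG_n\to[0,1]$ if
\begin{align}
|x(U)-\mu(U)|&\le\eps_n,\label{C1}\\
|x(U)-x(V)|&\le\mu(H(B))+2\eps_m.\label{C2}
\end{align}
Here (\ref{C1}) is required for all $U\in\cG_n$, and (\ref{C2}) for all
$m\ge n$, all finite $B\subset\N_m$ and all $U,V\in\cG_n$ with
$U\sd V\subset H(B)$. These conditions involve only the restriction of
$\mu$ to $\cG_n$. The case $m=n$ of (\ref{C2}) follows from (\ref{C1}).

Let $e_n$ be the restriction of $\delta_\emptyset$ to $\cG_n$. If $\mu$
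controls $x$ then
\begin{equation}\label{inW}
x-e_n\in W_n\qquad\mbox{and}\qquad
\norm{x-e_n}_{X_n}\le\rho_n(\mu)+\eps_n.
\end{equation}
The first assertion follows from (\ref{gap}), (\ref{C2}) and
$e_n(U)=e_n(U|k)$. The second follows from (\ref{C1}) and
$|\mu(U)-e_n(U)|\le\mu(H(s(U)))$.\medskip

We now fix $n$ and define a map
$\psi_n=\theta\circ\phi:l^\infty(\cG_{n+1})\to l^\infty(\cG_n)$. The
factor $\phi$ distributes the label $n$. The factor $\theta$ removes small
oscillations, which will allow us to pass to the reflexive norms.

For finite $A\subset\N_{n+1}$ define $\tau_A:\Omega\to\Omega$ by
\[
\tau_A(C)=\begin{cases}
C\cap\N_{n+1}&\mbox{if }C\cap A\neq\emptyset,\\
\{n\}\cup(C\cap\N_{n+1})&\mbox{if }C\cap A=\emptyset.
\end{cases}
\]
For $U\in\cG_n$ put $U^A=\tau_A^{-1}(U)$. Then
$s(U^A)\subset(s(U)\cup A)\cap\N_{n+1}$, and $U^A=U$ if $U\in\cG_{n+1}$.

Write $L=L_n$. For $0\le l\le L$ let $\cC_l$ consist of the laws of those
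random sets $A\subset\N_{n+1}$ which are covered by $2^l$ random sets of
class $\cA_{N_{n+1}}$. We have
$\cC_0\subset\dots\subset\cC_L\subset\cP_{n+1}$, and for $l<L$ the union
of two sets of class $\cC_l$ is of class $\cC_{l+1}$. Define
\begin{equation}\label{defphi}
\phi x(U)=\frac1L\sum_{l=0}^{L-1}\ \sup_{\pi\in\cC_l}\ \inf_{\pi'\in\cC_l}
\ \E\,x(U^{A\cup A'}),
\end{equation}
where $A$ and $A'$ are independent with laws $\pi$ and $\pi'$.

For $k\ge n$ put $\eta_k=\eps_{n+2}-\eps_{k+2}$. Given
$a\in l^\infty(\cG_n)$ and $U\in\cG_n$, let $t_n=a(U|n)$, and for $k>n$
let $t_k$ be the point of the real interval
$[a(U|k)-\eta_k,\,a(U|k)+\eta_k]$ which is nearest to $t_{k-1}$. These
intervals eventually increase, so $(t_k)$ is eventually constant. Let
$\theta a(U)$ be its final value. Both $\phi$ and $\theta$ send
$[0,1]$-valued functions to $[0,1]$-valued functions, and
$\norm{\theta a-a}_\infty\le\eps_{n+2}$. Since $t_k$ is the median of
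$t_{k-1}$ and the two numbers $a(U|k)\pm\eta_k$, induction gives
\begin{equation}\label{theta1}
|\theta a(U)-\theta b(V)|\le\max_{k\ge n}|a(U|k)-b(V|k)|.
\end{equation}
Furthermore, for $k\ge n$,
\begin{equation}\label{theta2}
\theta a(U)=\theta a(U|k)\qquad\mbox{if }
|a(U|j)-a(U|k)|\le\eps_{k+3}\mbox{ for all }j>k.
\end{equation}
Indeed, in this case $|t_k-a(U|j)|\le\eta_k+\eps_{k+3}=\eta_{k+1}\le\eta_j$
for $j>k$, so that both sides are equal to $t_k$.

\begin{lemma}\label{lip}
For all $x,y\in l^\infty(\cG_{n+1})$ we have
\[
\norm{\psi_nx-\psi_ny}_\infty\le\norm{x-y}_\infty,\qquad
\norm{\psi_nx-\psi_ny}_{X_n}\le\norm{x-y}_{X_{n+1}}.
\]
\end{lemma}
\begin{pf}
From (\ref{defphi}) we obtain
\begin{equation}\label{phi1}
|\phi x-\phi y|(U)\le\sup\{\E|x-y|(U^A):A\mbox{ of class }\cC_L\}.
\end{equation}
Together with (\ref{theta1}) this proves the first inequality.

Let $G$ be $n$-admissible. By (\ref{theta1}),
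$|\theta a-\theta b|(G)\le|a-b|(G|\kappa)$ for an index $\kappa$ which
depends on $G$. Since $G|\kappa$ is again $n$-admissible, $\theta$ is
nonexpansive for the norm of $X_n$.

To treat $\phi$, let $\delta>0$ and take sets $A_1,\dots,A_{N_n}$ as in
(b) for $s(G)$. Conditionally on each event $G=U$, choose a random set $A$
which attains the supremum in (\ref{phi1}) up to $\delta$, together with
$2^L$ sets of class $\cA_{N_{n+1}}$ which cover it. Call these covering
sets $A_i$, $N_n<i\le N_{n+1}$. By convexity their unconditional laws
belong to $\cA_{N_{n+1}}\subset\cA_i$. As
\[
s(G^A)\subset(A_1\cup\dots\cup A_{N_{n+1}})\cap\N_{n+1},
\]
the random element $G^A$ is $(n+1)$-admissible. Hence
\[
\E|\phi x-\phi y|(G)\le\E|x-y|(G^A)+\delta\le\norm{x-y}_{X_{n+1}}+\delta,
\]
and the second inequality follows.
\end{pf}

The averaging over $l$ in (\ref{defphi}) has the effect that $\phi$ almost
maps measures to measures.

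\begin{lemma}\label{extend}
For every $\mu\in M$ there is $\mu'\in M$ such that $\mu'=\mu$ on
$\cG_{n+1}$ and $\mu'(H_n)\ge1-\rho_{n+1}(\mu)$, and such that $\mu'$
controls both $\phi x$ and $\psi_nx$ whenever $\mu$ controls
$x:\cG_{n+1}\to[0,1]$.
\end{lemma}
\begin{pf}
Let $c_l$ be the supremum of $\E\,\mu(H(A))$ over the sets $A$ of class
$\cC_l$, so that $0\le c_0\le\dots\le c_L\le1$. For $l<L$ choose $B_l$ of
class $\cC_l$ with $\E\,\mu(H(B_l))\ge c_l-1/L$, and put
$\Delta_l=c_{l+1}-c_l+1/L$. For every $A$ of class $\cC_l$ we have
\begin{equation}\label{cover}
\E\,\mu\bigl(H(A)\setminus H(B_l)\bigr)
=\E\,\mu(H(A\cup B_l))-\E\,\mu(H(B_l))\le\Delta_l.
\end{equation}
Moreover $\frac1L\sum_{l<L}\Delta_l\le2/L=\eps_{n+2}$. Define
\[
\mu'=\frac1L\sum_{l=0}^{L-1}\E\,(\mu\circ\tau_{B_l}^{-1}).
\]
Then $\mu'=\mu$ on $\cG_{n+1}$. Since $\cC_l\subset\cP_{n+1}$, also
$\mu'(H_n)\ge1-\rho_{n+1}(\mu)$.

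We check (\ref{defM}) for $\mu'$. For $m<n$ we have $\mu'(H_m)=0$. For
$m>n$ the condition concerns only sets in $\cG_{n+1}$. For $m=n$ the set
$A$ is of class $\cC_0$. Taking it independent of the $B_l$, we obtain the
condition from (\ref{cover}), because
$\tau_{B_l}^{-1}(H_n\cap H(A))=H(A)\setminus H(B_l)$. Thus $\mu'\in M$.

The maps $\tau_{A\cup B_l}$ and $\tau_{B_l}$ agree outside
$H(A)\setminus H(B_l)$. So (\ref{cover}) gives
\[
|\E\,\mu(U^{A\cup B_l})-\E\,\mu(U^{B_l})|\le\Delta_l
\]
for all $U\in\cG_n$ and all $A$ of class $\cC_l$. Regard $\mu$ as a
function on $\cG_{n+1}$. In (\ref{defphi}) use the law of $B_l$ as $\pi$
for a lower estimate and as $\pi'$ for an upper estimate. This shows that
$|\phi\mu(U)-\mu'(U)|\le\eps_{n+2}$.

Now let $\mu$ control $x$. By (\ref{C1}) and (\ref{phi1}),
\[
|\phi x(U)-\mu'(U)|\le\eps_{n+1}+\eps_{n+2},\qquad
|\psi_nx(U)-\mu'(U)|\le\eps_{n+1}+2\eps_{n+2}=\eps_n.
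\]
Hence (\ref{C1}) holds for both functions, and with it the case $m=n$ of
(\ref{C2}). Let $m>n$, $B\subset\N_m$ and $U\sd V\subset H(B)$. Then
$U^A\sd V^A\subset\tau_A^{-1}(H(B))=H(B)$ for all $A$, and therefore
\[
|x(U^A)-x(V^A)|\le\mu(H(B))+2\eps_m=\mu'(H(B))+2\eps_m.
\]
By (\ref{defphi}) this implies (\ref{C2}) for $\phi x$. Finally
$(U|k)\sd(V|k)\subset H(B)$ for every $k$, so (\ref{theta1}) yields
(\ref{C2}) for $\psi_nx$.
\end{pf}

\begin{lemma}\label{reflip}
If each of the functions $x,y:\cG_{n+1}\to[0,1]$ is controlled by some
element of $M$, then $\norm{\psi_nx-\psi_ny}_{E_n}\le\norm{x-y}_{E_{n+1}}$.
\end{lemma}
\begin{pf}
By Lemma \ref{extend} there are $\mu_1,\mu_2\in M$ which control $\phi x$
and $\phi y$, respectively. Put $\mu=(\mu_1+\mu_2)/2$. Call a function $v$
on $\cG_n$ {\em flat} if $v(U)=v(U|k)$ for all $n$-gaps $(U,k,m)$ with
$\gamma_\mu(U,m)<\eps_{k+4}$. A flat function with values in $[-1,1]$
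belongs to $W_n$, because for all other gaps the right hand side of
(\ref{defW}) is at least $2$.

If $(U,k,m)$ is an $n$-gap with $\gamma_\mu(U,m)<\eps_{k+4}$, then
(\ref{gap}) and (\ref{C2}) give
\[
|\phi x(U|j)-\phi x(U|k)|\le2\gamma_\mu(U,m)<\eps_{k+3}
\qquad\mbox{for all }j>k,
\]
and likewise for $y$. By (\ref{theta2}) the function $w=\psi_nx-\psi_ny$
is flat.

Fix $j\in\N$ and $\lambda>\norm{x-y}_{n+1,j}$. There is a function $u$
with $\norm u_\infty\le\lambda2^j$ and
$\norm{x-y-u}_{X_{n+1}}\le\lambda2^{-j}$. Let $w_1$ be the truncation of
$w$ to the interval $[-\lambda2^j,\lambda2^j]$. It is flat, hence
$w_1\in\lambda2^jW_n$. By the first inequality of Lemma \ref{lip} we have
$|\psi_n(y+u)-\psi_ny|\le\lambda2^j$. Therefore, pointwise,
\[
|w-w_1|=(|w|-\lambda2^j)^+\le|\psi_nx-\psi_n(y+u)|.
\]
The second inequality of Lemma \ref{lip} now gives
$\norm{w-w_1}_{X_n}\le\lambda2^{-j}$. Thus
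$\norm w_{n,j}\le\norm{x-y}_{n+1,j}$ for every $j$, and it remains to sum
the squares.
\end{pf}

We can now put the levels together.

\begin{theorem}\label{main}
There are a $c_0$-sum $X$ of separable reflexive Banach spaces, a nonempty
weakly compact convex subset of $X$, and a contractive self-map of this
set which has no fixed point.
\end{theorem}
\begin{pf}
Let $X$ be the $c_0$-sum of the spaces $E_n$, where $E_n$ carries the norm
$(1-\eps_n)\norm\cdot_{E_n}$. Let $K$ be the set of all sequences
$x=(x_n)$ of functions $x_n:\cG_n\to[0,1]$ such that a single $\mu\in M$
controls every $x_n$. It contains $e=(e_n)$, which is controlled by
$\delta_\emptyset$. Conditions (\ref{C1}) and (\ref{C2}) are convex and
closed in the pair $(x,\mu)$, and $M$ is convex and compact. Hence $K$ is
convex, and it is compact in the product $\prod_n[0,1]^{\cG_n}$.

For $x\in K$, it follows from (\ref{inW}), Lemma \ref{null} and
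(\ref{small}) that $x_n-e_n\in W_n$ and $\norm{x_n-e_n}_{E_n}\to0$. So
$K-e$ lies in the unit ball of $X$. On this ball the weak topology is the
product of the weak topologies of the summands, that is, the topology of
pointwise convergence. Thus $K-e$ is weakly compact. We work with its
translate $K$.

For $x\in K$ and $n\in\N$ define $y=J_nx$ by
\[
y_m=x_m\quad(m>n),\qquad y_m=\psi_my_{m+1}\quad(m=n,n-1,\dots,1).
\]
Start from a measure which controls all $x_m$ and apply Lemma \ref{extend}
at the levels $n,n-1,\dots,1$. The step at level $m$ does not change the
measure on $\cG_{m+1}$, so the last measure controls all $y_m$. Hence
$J_nK\subset K$. Since $K-e$ is closed, bounded and convex,
\[
T=\sum_{n=1}^\infty2^{-n}J_n
\]
maps $K$ into $K$.

Let $x\ne z$ in $K$. For $m\le n$, Lemma \ref{reflip} gives
\[
(1-\eps_m)\norm{(J_nx-J_nz)_m}_{E_m}
\le(1-\eps_m)\norm{x_{n+1}-z_{n+1}}_{E_{n+1}}<\norm{x-z}.
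\]
For $m>n$ the left hand side is at most $\norm{x-z}$. Hence each
coordinate of $Tx-Tz$ has norm strictly less than $\norm{x-z}$. The norm
of $X$ is attained at some coordinate, so $T$ is contractive.

Suppose that $Tx=x$, and let $\mu\in M$ control all $x_n$. We have
$(J_mx)_n=x_n$ for $m<n$, $(J_nx)_n=\psi_nx_{n+1}$, and $(J_mx)_n\ge0$ for
$m>n$. Therefore
\[
x_n\ge(1-2^{1-n})x_n+2^{-n}\psi_nx_{n+1},
\]
that is $2x_n\ge\psi_nx_{n+1}$. Evaluate at $H_n$. From
$\mu(H_n)\le\rho_n(\mu)$, (\ref{C1}) and Lemma \ref{extend} we obtain
\[
2(\rho_n(\mu)+\eps_n)\ge2x_n(H_n)\ge(\psi_nx_{n+1})(H_n)
\ge1-\rho_{n+1}(\mu)-\eps_n.
\]
For large $n$ this contradicts Lemma \ref{null}.
\end{pf}

\begin{corollary}
There is an M-embedded Banach space with separable dual which fails the
weak fixed point property. In particular, failure of this property does
not imply the presence of an isomorphic copy of $l^1$.
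\end{corollary}
\begin{pf}
Reflexive spaces are M-embedded, and M-embeddedness passes to $c_0$-sums
\cite[III.1.6]{HWW}. The dual of $X$ is the $l^1$-sum of the separable
spaces $E_n'$.
\end{pf}

By \cite{OAI} each summand has the fixed point property, so the weak fixed
point property is not stable under $c_0$-sums. The theorems of \cite{Ma}
and \cite{DR} do not extend to reflexive spaces either:

\begin{corollary}
There are separable reflexive spaces $E$ and $F$ such that $c_0(E)$ and
the space $K(F)$ of compact operators on $F$ fail the weak fixed point
property.
\end{corollary}
\begin{pf}
If $E$ is the $l^2$-sum of the $E_n$ then $X$ embeds isometrically into
$c_0(E)$. Put $F=l^2\oplus_2l^2(E)$. Assigning to $(x_n)\in c_0(E)$ the
operator $((\alpha_n),y)\mapsto(0,(\alpha_nx_n))$ embeds $c_0(E)$
isometrically into $K(F)$.
\end{pf}

Complex examples are obtained by complexifying $E$. All these spaces
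contain $c_0$. We do not know whether a space which contains neither $c_0$
nor $l^1$ can fail the weak fixed point property.\medskip

We close with Banach lattices. Spaces with a $1$-unconditional basis have
the weak fixed point property by a theorem of Lin \cite{Lin}. For general
lattices not even a separable dual is sufficient.

\begin{proposition}\label{lattice}
There is a Banach lattice with separable dual which fails the weak fixed
point property.
\end{proposition}
\begin{pf}
Let $Z_n$ be the Banach lattice of functions $v$ on $\cG_n$ with
\[
\norm v_{Z_n}=\sup\{(\E\,v(G)^2)^{1/2}:G\mbox{ is $n$-admissible}\}<\infty.
\]
For $k\ge n$ the formula $P_kv(U)=v(U|k)$ defines a finite rank projection
of norm one on $Z_n$. The ranges of the $P_k$ form an increasing sequence
of sublattices. Let $D_n$ be their union and $Y_n$ its closure.

On $W_n$ we have $\norm v_{Z_n}^2\le\norm v_{X_n}$. By Lemma
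\ref{compact}, every subsequence of a pointwise null sequence in $W_n$ has
convex combinations of arbitrarily small norm in $X_n$, hence in $Z_n$. So
the weak topology of $Z_n$ coincides on $W_n$ with the pointwise one. By
(\ref{defW}) we have $P_kW_n\subset W_n$, and $P_kv\to v$ pointwise.
Therefore $W_n\subset Y_n$. If we square (\ref{theta1}) and (\ref{phi1})
and use Jensen's inequality, the proof of Lemma \ref{lip} gives
$\norm{\psi_nx-\psi_ny}_{Z_n}\le\norm{x-y}_{Z_{n+1}}$. The proof of
Theorem \ref{main} now applies with $Y_n$ in place of $E_n$, and the
resulting $c_0$-sum is a Banach lattice.

It remains to show that $Y_n'$ is separable. We prove that $P_k'f\to f$ in
norm for each $f\in Y_n'$ of norm one. Otherwise there are $\delta>0$,
$k_i\to\infty$ and $v_i\in D_n$ with $\norm{v_i}_{Z_n}\le2$,
$P_{k_i}v_i=0$ and $f(v_i)>\delta$. In particular $v_i\to0$ pointwise on
$\cG_n$. Consider the functionals $v\mapsto\E(h\,v(G))$, where $G$ is
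$n$-admissible and $h\ge0$ is a random variable with $\E h^2\le1$. They
form a convex set which norms the nonnegative functions. As in the proof
of Lemma \ref{compact} we find such pairs $(G_j,h_j)$ with
$\E(h_j|v_i(G_j)|)>\delta$ for $i\le j$.

Let $\Gamma$ be the compact metrizable space of all sequences
$(U_k)_{k\ge n}$ in $\cG_n$ with $U_k=U_{k+1}|k$; each coordinate ranges
over a finite set. Identify $U\in\cG_n$ with the eventually constant
sequence $(U|k)_k$. The functions in $D_n$ extend continuously to
$\Gamma$. After passing to a subsequence we may assume that the laws of
$G_j$ converge to a probability $\pi$ on $\Gamma$, that the functionals
$u\mapsto\E(h_ju(G_j))$ converge pointwise on $C(\Gamma)$ to some
$\sigma$, and that the laws of $s(G_j)$ converge to some $\nu$. By the
Cauchy-Schwarz inequality $|\sigma(u)|\le\norm u_{L^2(\pi)}$, so
$\sigma=h\pi$ with $h\in L^2(\pi)$.

For fixed $k$ the clopen subsets $\{U_m\neq U_k\}$ of $\Gamma$ increase
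with $m\ge k$, and
\[
\pi\{U_m\ne U_k\}\le\nu\bigl(H([k,m))\bigr)
\le\nu\{C:C\cap\N_k\neq\emptyset\}.
\]
By Lemma \ref{thin} the last number tends to $0$ as $k\to\infty$. Hence
$\pi$ is carried by $\cG_n$. The sequence $(|v_i|)$ is thus bounded in
$L^2(\pi)$ and tends to $0$ almost everywhere, so it is weakly null in
$L^2(\pi)$. This contradicts $\int h|v_i|\,d\pi\ge\delta$.
\end{pf}

\end{document}
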